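# Exchangeable measures for subshifts: the regenerative and the ephemeral case

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aaronson, Nakada and Sarig gave de Finetti theorems for $\beta$-shifts and for countable Markov shifts, assuming in the latter case that some state occurs infinitely often. We extend their description to any Borel constraint with a recurring follower set, and then turn to the opposite, ephemeral, case. For a transient group extension of a positively recurrent Markov chain, the ergodic components under finite permutations are the conditional measures given the occupation numbers. This covers every transient random walk on a countable group, with no moment or entropy condition. Homogeneity cannot be dropped: we construct a graph on which simple random walk has an exchangeable event that the occupation numbers do not determine.

## §0 Introduction

**Exchangeability.** Let $S$ be countable and $\mathbb Z_+=\{0,1,\dots\}$. For $x,y\in S^{\mathbb Z_+}$ write $x\sim y$ if $y$ is obtained by permuting finitely many coordinates of $x$. A *holonomy* of a Borel set $\Omega\subset S^{\mathbb Z_+}$ is a Borel bijection $\kappa$ between subsets of $\Omega$ with $\kappa x\sim x$. A measure on $\Omega$ is *exchangeable* if all holonomies preserve it. Let $\mathcal I$ be the $\sigma$-algebra of $\sim$-invariant Borel sets. A non-zero measure is *ergodic* if $\mathcal I$ is trivial for it.

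For a word or a sequence $x$, let $N_s(x)$ count the occurrences of $s$ in $x$. The *occupation numbers* $N=(N_s)_{s\in S}$ generate a $\sigma$-algebra $\mathcal N\subset\mathcal I$. We call a measure *ephemeral* if all the $N_s$ are finite almost everywhere.

By [ANS, Theorems 5.2, 5.3], a locally finite ergodic exchangeable measure on a countable Markov shift is, after a finite initial block, a conformal Markov measure, provided it is not ephemeral. Theorem 9.0 of that paper is an analogue for $\beta$-shifts, and Corollary 4.6 gives the ergodic components of conservative Markov measures. Ephemeral measures appear there only in examples, and the decomposition of transient random walks is raised at the end of its §6. (Numbers refer to the arXiv version.)

**Earlier work on the ephemeral case.** Kaimanovich [K] asked for which transient Markov chains $\mathcal I=\mathcal N$ modulo null sets.

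James and Peres [J-P] proved equality when there are infinitely many strong cutpoints. This covers walks with bounded steps on $\mathbb Z^d$ and, with [Bl], simple random walks on transient Cayley graphs. Nearest-neighbour chains on trees are treated in [JLP].

For a random walk on a group $\Gamma$, the question concerns a Poisson boundary of $\mathbb Z\wr\Gamma$. Following [E] and [L-P], the strongest result is due to Frisch and Silva [F-S]. It implies that, for steps of *finite entropy*, $\mathcal I$ is generated by $N$ and the Poisson boundary of the walk.

Halberstam and Hutchcroft [H-H] proved the analogous statement for transition counts, conjectured in [D-F], for all transient partially exchangeable processes. In our language this settles the case of edge shifts. We know of no earlier example of a chain with a fixed starting point for which $\mathcal I\ne\mathcal N$.

**Aim.** We prove three things.

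1. *Regenerative measures.* The description in [ANS] extends to every Borel set $\Omega$ on which some follower set recurs (Theorem 1.0). This includes all sofic shifts. For $\beta$-shifts it gives an exact list (Theorem 2.0), which contains measures missing from [ANS, Theorem 9.0].
2. *Ephemeral measures.* We have $\mathcal I=\mathcal N$ for every transient group extension of a positively recurrent chain (Theorem 3.0). This is the main result. It answers Kaimanovich's question for all random walks on all countable groups, and gives a de Finetti representation in the case that [ANS] excludes (Corollary 3.1).
3. *A counterexample.* There is an exchangeable Markov measure on a locally compact mixing Markov shift for which $\mathcal I\neq\mathcal N$ (Theorem 7.0). So the theorem of [H-H] does not extend to occupation numbers, even for simple random walk on a graph.

We do not parametrize all the ephemeral ergodic measures of an arbitrary Markov shift. By (3), occupation numbers cannot do so, even for the components of a Markov measure.

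**Programme.** Given $N$, a two-sided trajectory is a random Hamiltonian path through the set of its visits. If $\mathcal I\neq\mathcal N$, then by homogeneity each step of this path carries a fixed positive amount of information about the remote future. This principle comes from the entropy theory of random walks [K-V].

On the other hand, the parts of the path inside and outside a finite set share little information when the path seldom leaves the set. If it leaves $b$ times, the exits can be joined to the entrances in $b!$ ways, which is too many to record. We use instead the discovery of Raz and Spieker [R-S] that the matrix saying which two matchings form a single cycle has only exponential rank. All entropies in the argument are those of finite-valued variables, so the step distribution is unrestricted.

The three parts of the paper correspond to (1)–(3) and are independent of each other.

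# Part I. Regenerative measures

## §1 Follower sets and characters

**Loops.** For a Borel set $F\subset S^{\mathbb Z_+}$ and a word $u$, put $F_u:=\{y:uy\in F\}$. The non-empty sets $\Omega_w$ are the *follower sets* of $\Omega$. We say that $F$ *recurs along* $x\in\Omega$ if $\Omega_{x_0\dots x_{n-1}}=F$ for infinitely many $n$.

A word $u$ is a *loop* at $F$ if $F_u=F$. When $u$ is a loop, $uv$ is a loop iff $v$ is. So the loops form a free monoid $C^*$, generated by the prefix code $C$ of minimal non-empty loops.

A *character* at $F$ is a multiplicative function $\chi:C^*\to[0,1]$ such that $\chi(u)$ depends only on $N(u)$ and $\sum_{u\in C}\chi(u)=1$. Let $\mu_\chi$ be the law of $u_1u_2\cdots$, where the $u_i\in C$ are independent with distribution $\chi$. We write $w\mu$ for the image of a measure $\mu$ under $y\mapsto wy$.

The function $\log\chi$ is additive on the monoid $\{N(u):\chi(u)>0\}$, so it extends to a homomorphism $\bigoplus_S\mathbb Z\to\mathbb R$. Hence there are $z_s>0$ with $\chi(u)=\prod_s z_s^{N_s(u)}$ whenever $\chi(u)\ne0$. In this sense $\mu_\chi$ is conformal on its support.

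**Theorem 1.0.** *Let $\nu$ be an ergodic exchangeable measure on a Borel set $\Omega$, such that almost every point lies in a cylinder of finite measure. Suppose that $F$ recurs on a set of positive measure. Then there are a word $w$ with $\Omega_w=F$, a character $\chi$ at $F$ and $c>0$ such that*
$$\nu|_{wC^\infty}=c\cdot w\mu_\chi .$$
*These data determine $\nu$.*

*Proof.* The argument is of Choquet–Deny type (compare [DSW]). Put $Y:=F\cap C^\infty$. There are countably many words, so one of them satisfies $\Omega_w=F$ and $0<c:=\nu(wY)<\infty$. Since $wy\sim wy'$ iff $y\sim y'$, the formula $\mu(B):=\nu(wB)/c$ defines an ergodic exchangeable probability on $Y$.

We have $Y=\biguplus_{u\in C}uY$. For $B\subset Y$ put $\mu_u(B):=\mu(uB)$. A holonomy $\kappa$ of $Y$ gives another one, $uy\mapsto u\kappa(y)$, so $\mu_u$ is exchangeable.

Permuting finitely many blocks of $y=u_1u_2\cdots$ is also a holonomy of $Y$. Hence $(u_2,u_3,\dots)$ has the same law as $(u_1,u_2,\dots)$, that is, $\sum_u\mu_u=\mu$. The density $d\mu_u/d\mu$ therefore exists. It is invariant, so it is a constant $\chi(u)$.

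Extend $\chi$ multiplicatively. Then $\mu(uB)=\chi(u)\mu(B)$ for all $u\in C^*$, whence $\mu=\mu_\chi$. If $u,u'$ are loops with $N(u)=N(u')$, then $\chi(u)=\mu(uY)=\mu(u'Y)=\chi(u')$. So $\chi$ is a character.

Finally, an ergodic invariant measure is determined by its restriction to a set of positive measure [ANS, Proposition 1.0]. ∎

**Examples.**

1. In a Markov shift $\Omega_w$ depends only on the last letter of $w$. So a follower set recurs as soon as $\nu$ is not ephemeral, and the conclusion is the excursion form of [ANS, Theorem 5.3].
2. A sofic shift has finitely many follower sets, so the recurrence hypothesis always holds.
3. In any subshift it holds if a synchronizing word occurs infinitely often.

## §2 $\beta$-expansions

Let $X_\beta$ be the $\beta$-shift, $\omega$ its lexicographically largest point, and $X_{\beta,0}$ the set of points which do not end in $\omega$. We need two facts from [ANS, §7]: the follower sets of $X_\beta$ are totally ordered by inclusion, and the largest one, $X_\beta$ itself, recurs along every point of $X_{\beta,0}$.

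**Theorem 2.0.** *The locally finite ergodic exchangeable measures on $X_{\beta,0}$ are exactly the positive multiples of the measures $\mu_\chi$, where $\chi$ is a character at $X_\beta$ with $\mu_\chi(X_{\beta,0})=1$.*

*Proof.* Let $x\sim x'$ in $X_{\beta,0}$, and take $n$ beyond the permuted coordinates. The follower sets of the two prefixes of length $n$ are nested, and the same inclusion holds at all later times. When the smaller one becomes $X_\beta$, so does the larger. Thus $\sim$ is generated on $X_{\beta,0}$ by the maps $uy\mapsto u'y$, where $u,u'$ are loops with $N(u)=N(u')$. These maps preserve $\mu_\chi$. Ergodicity of $\mu_\chi$ follows from the Hewitt–Savage law for the blocks.

Conversely, let $\nu$ be as in the statement and take $w,\chi,c$ from Theorem 1.0. Then $\mu_\chi(X_{\beta,0})=1$. Put $C_+:=\{u\in C:\chi(u)>0\}$.

Suppose that some block $u$ of $w$ is not in $C_+$, and let $v$ be $w$ with this block deleted. Local finiteness at a point of $vC_+^\infty\cap X_{\beta,0}$ gives $z\in C_+^*$ with $\nu[vz]<\infty$. The sets $vzC_+^juC_+^\infty$ $(j\ge0)$ are disjoint subsets of $[vz]$. Each is a holonomy image of $wzC_+^\infty$, so it has measure $c\chi(z)>0$. This is a contradiction.

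Hence $\chi(w)>0$. The ergodic measures $\nu$ and $c\chi(w)^{-1}\mu_\chi$ agree on $wC^\infty$, so they are equal. ∎

*Remark.* The zeros of $\chi$ need not come from forbidding letters. Let $\beta^5=\beta^4+\beta^3+1$, so that $\omega=(11000)^\infty$ and $C=\{0,\,10,\,11000\}$. No loop has more ones than zeros, so the indicator of $N_0(u)=N_1(u)$ is a character. Its measure is the point mass at $(10)^\infty\in X_{\beta,0}$. This is not among the measures $\mu_{J,H}$ listed in [ANS, Theorem 9.0], since those which use both letters charge $[0]$.

# Part II. Ephemeral Markov measures

## §3 Homogeneous chains

**The main theorem.** Let $p$ be a stochastic matrix on $S$, and $P_s$ the law of the chain started at $s$. We call $p$ *transient* if every state is transient. We call it *homogeneous* if

- a group $\Gamma$ acts freely on $S$, with $p(\gamma s,\gamma t)=p(s,t)$; and
- there is a $\Gamma$-invariant $\pi:S\to(0,\infty)$ with $\pi p=\pi$ and $\sum_{s\in S_0}\pi_s=1$, where $S_0$ is a set of orbit representatives.

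Every random walk on a countable group is homogeneous, with $\pi\equiv1$. So is every $\Gamma$-extension of an irreducible positively recurrent chain: lift the stationary distribution.

**Theorem 3.0.** *Let $p$ be homogeneous and transient.*

1. *$\mathcal I=\mathcal N$ mod $P_s$ for every $s\in S$.*
2. *If $p$ is irreducible, then $\mathcal I=\mathcal N$ mod $\sum_sP_s$.*

Part (1) is proved in §5 and part (2) in §6.

**Corollary 3.1.** *Let $p$ be irreducible, homogeneous and transient. Suppose that $\nu=\sum_sc_sP_s$ $(0<c_s<\infty)$ is exchangeable on the Markov shift of paths allowed by $p$. Disintegrate $\nu=\int\nu_N\,d\lambda(N)$ over a probability $\lambda$ equivalent to the distribution of $N$. Then almost every $\nu_N$ is a locally finite ergodic exchangeable measure. Every $\sigma$-finite exchangeable measure absolutely continuous with respect to $\nu$ is a mixture of the $\nu_N$.*

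*Proof.* By (2), this is the disintegration over $\mathcal I$, which is the ergodic decomposition [G-S]. Local finiteness follows from $\int\nu_N[s]\,d\lambda=c_s$. The density of an exchangeable measure with respect to $\nu$ is invariant, hence a function of $N$. ∎

**Reduction to the first step.** Put
$$q(x,t):=P_{x_0}(x_1=t\mid\mathcal N)(x),\qquad r(x,t):=P_{x_0}(x_1=t\mid\mathcal I)(x).$$
We choose versions for $x_0\in S_0$, with $q(x,\cdot)$ a probability vector, and extend them $\Gamma$-invariantly. Define
$$g(x,t):=1_{[r(x,t)>q(x,t)]},\qquad f(x):=g(x,x_1)-\sum_tq(x,t)g(x,t),$$
$$\delta:=\sum_{s\in S_0}\pi_s\int f\,dP_s .$$
Then $f$ is $\Gamma$-invariant, $|f|\le1$, and
$$g(x,\cdot)=g(x',\cdot)\quad\text{whenever }x\sim x'\text{ and }x_0=x'_0. \tag{3.1}$$

**Lemma 3.2.** *If $\delta\le0$, then part (1) of Theorem 3.0 holds.*

*Proof.* Conditioning on $\mathcal I$ gives $\int f\,dP_s=\int\sum_t(r-q)^+dP_s$. So $\delta\le0$ forces $r=q$ almost everywhere, for all $s\in S_0$ and hence for all $s$. This says that $x_1$ and $\mathcal I$ are conditionally independent given $N$:
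$$P_s(A\mid N,x_1)=P_s(A\mid N)\qquad(A\in\mathcal I,\ s\in S).$$

If $A\in\mathcal I$ and $w$ is a word, then $A_w\in\mathcal I$ and $N(wx)=N(w)+N(x)$. So the Markov property, with the last identity applied to the sets $A_w$, gives
$$P_s(A\mid N,x_0,\dots,x_{n+1})=P_s(A\mid N,x_0,\dots,x_n)\qquad(n\geq 0).$$
This constant martingale converges to $1_A$. Therefore $1_A=P_s(A\mid N)$. ∎

## §4 An information inequality for random tours

**Two lemmas on rank.** We write $H$ for entropy, $I$ for mutual information, and $h(\theta):=-\theta\log\theta-(1-\theta)\log(1-\theta)$. The first lemma is from [R-S] and the second is a standard estimate. We include the short proofs.

**Lemma 4.0.** *The matrix $\big(1_{[\tau\alpha\text{ is a }b\text{-cycle}]}\big)_{\tau,\alpha\in\mathrm{Sym}(b)}$ has rank at most $4^{b}$.*

*Proof.* Let $\rho$ be the representation of $\mathrm{Sym}(b)$ on the vectors of $\mathbb R^b$ with sum zero. If a permutation $\kappa$ has cycle lengths $\ell_i$, then
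$$\det(1-z\rho(\kappa))=(1-z)^{-1}\prod_i(1-z^{\ell_i}).$$
At $z=1$ this equals $b$ for a $b$-cycle and $0$ otherwise. Expansion in principal minors and the Cauchy–Binet formula give
$$\det(1-\rho(\tau)\rho(\alpha))=\sum_{|J|=|K|}(-1)^{|J|}\det\rho(\tau)_{JK}\,\det\rho(\alpha)_{KJ},$$
where $J,K\subset\{1,\dots,b-1\}$. Each term has rank at most one. ∎

**Lemma 4.1.** *Let $\xi,\eta$ be random variables, with $\xi$ finite-valued. If the vector $P(\xi=\cdot\mid\eta)$ lies almost surely in a fixed linear space of dimension $d$, then $I(\xi;\eta)\le\log d$.*

*Proof.* The operator $\varphi\mapsto E(\varphi(\xi)\mid\eta)$ is a contraction between $L^2$ spaces, of rank at most $d$. So its squared Hilbert–Schmidt norm is at most $d$:
$$\sum_a\frac{E\big[P(\xi=a\mid\eta)^2\big]}{P(\xi=a)}\le d .$$
Let $L$ be the ratio $P(\xi=a\mid\eta)/P(\xi=a)$ evaluated at $a=\xi$. The left side is $EL$, and $I(\xi;\eta)=E\log L\le\log EL$. ∎

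**Tours.** Let $V$ be countably infinite. A *tour* of $V$ is a permutation $\sigma$ of $V$ with a single orbit. We identify it with its set of arrows $(v,\sigma v)$. The *past* of $v$ is the sequence $(\sigma^{-j}v)_{j\ge0}$.

Let $W\subset V$ be finite and non-empty. Let $\sigma^{\rm in}$ consist of the arrows with both ends in $W$, and $\sigma^{\rm out}$ of all the others. A point $v\in W$ is an *exit* if $\sigma v\notin W$, and an *entrance* if $\sigma^{-1}v\notin W$. There are equally many of each, say $b\ge1$. A set $a$ of arrows within $W$ *fits* $\sigma^{\rm out}$ if $a\cup\sigma^{\rm out}$ is a tour.

Given weights $p(v,v')\ge0$, let $p(a)$ be the product of the weights of the arrows in $a$. A random tour is *Gibbs* if, for every $W$, the conditional law of $\sigma^{\rm in}$ given $\sigma^{\rm out}$ is proportional to $p(a)1_{[a\text{ fits }\sigma^{\rm out}]}$.

For the rest of this section $\sigma$ is a Gibbs tour, $W$ is fixed, $k:=|W|$, and $\theta:=E(b)/k$.

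**Proposition 4.2.** $I(\sigma^{\rm in};\sigma^{\rm out})\le k\,\big(2h(\theta)+\theta\log4\big)$.

*Proof.* Let $B$ record the set of entrances and the set of exits. It is a function of $\sigma^{\rm in}$, and also a function of $\sigma^{\rm out}$. Hence
$$I(\sigma^{\rm in};\sigma^{\rm out})=H(B)+I(\sigma^{\rm in};\sigma^{\rm out}\mid B).$$
Subadditivity of entropy and concavity of $h$ give $H(B)\le2kh(\theta)$.

Now condition on $B$. A possible value $a$ of $\sigma^{\rm in}$ splits $W$ into $b$ directed paths, some perhaps single points. It thus defines a bijection $\alpha_a$ from the entrances to the exits. Following $\sigma^{\rm out}$ leads from every exit but the last to an entrance. Sending the last exit to the first entrance completes this to a bijection $\tau$, which is determined by $\sigma^{\rm out}$.

The set $a$ fits $\sigma^{\rm out}$ iff $\tau\alpha_a$ is a $b$-cycle. So the conditional law of $\sigma^{\rm in}$ given $\sigma^{\rm out}$ is a multiple of the vector
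$$\big(p(a)1_{[\tau\alpha_a\text{ is a }b\text{-cycle}]}\big)_a .$$
By Lemma 4.0 these vectors span a space of dimension at most $4^b$ as $\tau$ varies. Lemma 4.1 gives $I(\sigma^{\rm in};\sigma^{\rm out}\mid B)\le E(b)\log4$. ∎

**Proposition 4.3.** *For $v,v'\in V$ let $g_{v,v'}$ be a Borel function of the tour with values in $[0,1]$. Assume that $g_{v,v'}$ takes the same value on any two tours which differ in finitely many arrows and give $v$ the same past. Put*
$$f_v:=g_{v,\sigma v}-\sum_{v'}P(\sigma v=v'\mid\text{past of }v)\,g_{v,v'} .$$
*Then*
$$\frac1k\sum_{v\in W}Ef_v\le\psi(\theta):=\theta+\sqrt{h(\theta)+\theta\log2}.$$

*Proof.* List $W$ as $v_1,\dots,v_k$ in the order of the tour. Let $\mathcal F_i$ be generated by the past of $v_i$. Put $J_i:=\sigma v_i$ if this point is in $W$, and $J_i:=*$ otherwise. Let $I_i:=I(J_i;\sigma^{\rm out}\mid\mathcal F_i)$.

*Step 1.* $\sum_iI_i\le I(\sigma^{\rm in};\sigma^{\rm out})$.

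The variable $J_i$ is a function of $(v_i,\sigma^{\rm in})$. For $i<k$, both $\mathcal F_i$ and $J_i$ are determined by $\mathcal F_{i+1}$. Hence
$$H(\sigma^{\rm in}\mid\mathcal F_i)\ge H(J_i\mid\mathcal F_i)+H(\sigma^{\rm in}\mid\mathcal F_{i+1}),$$
with the last term omitted when $i=k$. Summing gives $H(\sigma^{\rm in})\ge\sum_iH(J_i\mid\mathcal F_i)$.

Next, $\sigma^{\rm out}$ determines the past of $v_1$. Following the tour from there shows that $(\sigma^{\rm out},\mathcal F_i)$ and $(\sigma^{\rm out},J_1,\dots,J_{i-1})$ determine each other, and that $(\sigma^{\rm out},J_1,\dots,J_k)$ determines $\sigma$. By the chain rule,
$$H(\sigma^{\rm in}\mid\sigma^{\rm out})=\sum_iH(J_i\mid\mathcal F_i,\sigma^{\rm out}).$$
Subtract this from the previous bound.

*Step 2.* $Ef_{v_i}\le P(J_i=*)+\sqrt{I_i/2}$.

Put $G_i(j):=g_{v_i,j}$ for $j\in W$, and $G_i(*):=0$. By hypothesis $G_i$ is determined by $(\sigma^{\rm out},\mathcal F_i)$. The event $[v_i=v]$ is determined by the past of $v$, and on this event conditioning on $\mathcal F_i$ is conditioning on that past. Since $0\le g\le1$,
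$$f_{v_i}\le1_{[J_i=*]}+G_i(J_i)-\sum_jP(J_i=j\mid\mathcal F_i)G_i(j).$$
The expectation of the last two terms is
$$E\sum_j\big(P(J_i=j\mid\mathcal F_i,\sigma^{\rm out})-P(J_i=j\mid\mathcal F_i)\big)G_i(j).$$
This is at most the mean total variation distance between the two conditional laws. By Pinsker's and Jensen's inequalities, it is at most $\sqrt{I_i/2}$.

To finish, sum over $i$. We have $\sum_iP(J_i=*)=k\theta$ and $\sum_i\sqrt{I_i/2}\le\sqrt{k\sum_iI_i/2}$. Now apply Step 1 and Proposition 4.2. ∎

## §5 Proof of Theorem 3.0: fixed initial state

By Lemma 3.2 it suffices to show that $\delta\le0$.

*Step 1. Trajectories as tours.*

Take the $\sigma$-finite stationary Markov measure on $S^{\mathbb Z}$ given by $\pi$ and $p$. Since $\sum_np^n(s,s)<\infty$, almost every trajectory visits each state finitely often. In this section $N$ denotes the two-sided occupation numbers.

Label the visits to each state $s$ by $1,\dots,N_s$ in uniformly random order, independently for different $s$. Let $y_j$ be the pair consisting of $x_j$ and its label. The resulting measure $\tilde m$ on sequences $y$ is invariant under the shift $T$ and under $\Gamma$. The rule $\sigma y_j:=y_{j+1}$ defines a tour of
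$$V_N:=\{(s,i):1\le i\le N_s\},$$
and $y\leftrightarrow(N,\sigma,y_0)$ is a bijection. We give an arrow the transition probability of its states as weight. We write $x^v$ for the sequence of states of $v,\sigma v,\sigma^2v,\dots$

We now forget the origin of time, as in the construction of random interlacements [Sz]. For $v\in S\times\{1,2,\dots\}$ let $Q^v$ be the image of the finite measure $\tilde m|_{[y_0=v]}$ under $y\mapsto(N,\sigma)$. The map $T^j$ preserves $\tilde m$ and $(N,\sigma)$, and sends $[y_0=v,\,y_j=v']$ onto $[y_{-j}=v,\,y_0=v']$. Summing over $j$ shows that $Q^v=Q^{v'}$ on $[v,v'\in V_N]$. So there is a single measure $Q$ whose restriction to each $[v\in V_N]$ is $Q^v$, and
$$\int\Phi\,d\tilde m=\int\sum_{v\in V_N}\Phi(N,\sigma,v)\,dQ. \tag{5.1}$$

The sets $[v\in V_N]$ have finite measure, so the distribution $\lambda$ of $N$ under $Q$ is $\sigma$-finite. Disintegrate $Q=\int Q_N\,d\lambda(N)$, where $Q_N$ is a probability on the tours of $V_N$. The group $\Gamma$ is countable and preserves $Q$. By uniqueness of disintegration, $Q_{\gamma N}=\gamma Q_N$ almost everywhere.

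*Step 2. Almost every $Q_N$ is Gibbs.*

Fix a finite $W$ and work on $[W\subset V_N]$, where $\sigma^{\rm out}$ determines $N$. Let $a,a'$ be sets of arrows in $W$, and let $\mathcal B$ be a Borel set of values of $\sigma^{\rm out}$ which both of them fit. It suffices to show that
$$p(a')\,Q(\sigma^{\rm in}=a,\ \sigma^{\rm out}\in\mathcal B)=p(a)\,Q(\sigma^{\rm in}=a',\ \sigma^{\rm out}\in\mathcal B). \tag{5.2}$$

Let $u$ be the predecessor of the first entrance and $u'$ the successor of the last exit. After splitting $\mathcal B$ into countably many pieces, we may assume that $u$, $u'$ and the finite paths of $\sigma^{\rm out}$ from $W$ to $W$ are constant on $\mathcal B$. The stretch of the tour from $u$ to $u'$ is then a fixed word $z$ if $\sigma^{\rm in}=a$, and a fixed rearrangement $z'$ of it if $\sigma^{\rm in}=a'$.

Compute both sides of (5.2) with $Q^u$. The permutation of times which turns $z$ into $z'$ fixes the two ends of the stretch, and maps one event onto the other. It respects the uniform labelling. It changes the product of the transition probabilities along the stretch from $c\,p(a)$ to $c\,p(a')$, with the same $c$. This proves (5.2).

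*Step 3. For almost every $N$, all $v\in V_N$ and all $t\in S$,*
$$Q_N(\sigma v\text{ has state }t\mid\text{past of }v)=q(x^v,t).$$

Normalize $\tilde m$ on $[x_0=s]$. Then $x^+=(x_j)_{j\ge0}$ has law $P_s$ and is independent of $x^-=(x_j)_{j<0}$. Given $x^-$, the variables $N$ and $N(x^+)$ determine each other. The conditional law, given $x$, of the labels at times $j\le0$ depends only on $(x^-,N)$. Hence the conditional probability of $[x_1=t]$ given $N$ and $(y_j)_{j\le0}$ is $q(x^+,t)$. Now restrict to $[y_0=v]$.

*Step 4. Averaging along the trajectory.*

Put $g_{v,v'}:=g(x^v,\text{state of }v')$. Suppose that two tours of $V_N$ differ in finitely many arrows and give $v$ the same past. Their futures from $v$ enumerate the same set and share an infinite final segment, so they differ by a finite permutation. By (3.1), the hypothesis of Proposition 4.3 holds. By Step 3, $f_v=f(x^v)$ almost surely.

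Define
$$D(N,v):=\int f(x^v)\,dQ_N,\qquad c(N,v,v'):=Q_N(\sigma v=v').$$
Proposition 4.3 says that, for almost every $N$ and for *all* finite non-empty $W\subset V_N$,
$$\frac1{|W|}\sum_{v\in W}D(N,v)\le\psi\Big(\frac1{|W|}\sum_{v\in W,\ v'\notin W}c(N,v,v')\Big). \tag{5.3}$$

Let $\mathbf P$ be the restriction of $\tilde m$ to $[x_0\in S_0]$, which is a probability. This set and its image under $T$ are both fundamental domains for $\Gamma$. So $\int\Phi\circ T\,d\mathbf P=\int\Phi\,d\mathbf P$ for bounded $\Gamma$-invariant $\Phi$. The functions $D$ and $c$ are $\Gamma$-invariant. Using (5.1), we get for every $j$
$$\int D(N,y_j)\,d\mathbf P=\int D(N,y_0)\,d\mathbf P=\int f(x^+)\,d\mathbf P=\delta .$$
Likewise $a_n:=\int c(N,y_j,y_{j+n})\,d\mathbf P$ does not depend on $j$. Since $y$ enumerates $V_N$, we have $\sum_{n\in\mathbb Z}a_n=1$.

Because (5.3) holds for all $W$ at once, we may take $W=\{y_0,\dots,y_{k-1}\}$. Call the argument of $\psi$ then $\theta_k(y)$. Integration gives $\delta\le\int\psi(\theta_k)\,d\mathbf P$, while
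$$\int\theta_k\,d\mathbf P=\sum_{n\in\mathbb Z}a_n\frac{\min(|n|,k)}k\xrightarrow[k\to\infty]{}0 .$$
The function $\psi$ is continuous on $[0,1]$ and $\psi(0)=0$. Hence $\delta\le0$, and part (1) is proved. ∎

## §6 Varying the initial state

Finite permutations may move $x_0$, so part (2) needs a further argument. It does not use homogeneity.

**Proposition 6.0.** *Let $p$ be irreducible and transient. If $\mathcal I=\mathcal N$ mod $P_s$ for every $s$, then $\mathcal I=\mathcal N$ mod $\sum_sP_s$.*

*Proof.* Fix a state $o$ and a probability $P=\sum_sc_sP_s$ with all $c_s>0$. Consider the equivalence relation on $S$ generated by having a common predecessor. Each of its classes $U$ satisfies $p(s,U)\in\{0,1\}$ for all $s$.

*Step 1. The class of $x_0$ is a function of $N$ mod $P$.*

We use cut-off functions built from hitting probabilities, in the spirit of [BGL]. Let $G(s):=P_s(N_o\ge1)$. This function is positive and superharmonic, and $G(x_n)\to0$ almost surely. Put
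$$\varphi_j:=\min(2,jG)-\min(1,jG).$$
Then $0\le\varphi_j\le1$, and $\varphi_j\to1$ pointwise. For fixed $j$, almost surely $\varphi_j(x_n)=0$ for all large $n$. By the conditional Borel–Cantelli lemma, $\sum_np\varphi_j(x_n)<\infty$ almost surely.

For a class $U$, the series
$$Y_j:=\sum_sN_s\cdot\big(\varphi_j1_U-p(\varphi_j1_U)\big)(s)$$
therefore converges absolutely, and defines a function of $N$. Summing along the trajectory gives $Y_j=(\varphi_j1_U)(x_0)+M_j$, where
$$M_j:=\sum_{n\ge0}p(x_n,U)\big(\varphi_j(x_{n+1})-p\varphi_j(x_n)\big)$$
is a sum of martingale differences.

For any superharmonic $\eta$ with $0\le\eta\le2$,
$$\sum_nE\big(\eta(x_{n+1})-p\eta(x_n)\big)^2\le4+\sum_nE\big[(\eta^2-(p\eta)^2)(x_n)\big]\le4+4\sum_nE\big[(\eta-p\eta)(x_n)\big]\le12 .$$
Each $\varphi_j$ is a difference of two such functions, so $(M_j)$ is bounded in $L^2(P)$.

Each single term of $M_j$ tends to $0$ boundedly as $j\to\infty$. Testing against functions of finitely many coordinates shows that $M_j\to0$ weakly. Thus $Y_j\to1_U(x_0)$ weakly. The claim follows because $L^2(\mathcal N)$ is weakly closed.

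*Step 2. If $s,s'$ are in the same class, there are words $w,w'$ beginning with $o$, with $N(w)=N(w')$, such that $ws$ and $w's'$ are admissible.*

If $s,s'$ have a common predecessor, take for $w=w'$ a path from $o$ to it. The property is symmetric, so it remains to check transitivity. Suppose $(w,w')$ serves for $(s,s')$, and $(z,z')$ serves for $(s',s'')$. Choose a word $v$ beginning with $s'$ such that $vo$ is admissible. Then $(zvw,\ w'vz')$ serves for $(s,s'')$.

*Step 3. Conclusion.*

Let $A\in\mathcal I$, and let $s,s',w,w'$ be as in Step 2. Let $A^*\in\mathcal I$ be the $\sim$-saturation of $wA$. The conditions $x\in A$, $wx\in A^*$ and $w'x\in A^*$ are equivalent. Write $1_{A^*}=\Phi(N)$ mod $P_o$. Then
$$1_A(x)=\Phi(N(w)+N(x))\quad\text{mod }P_s+P_{s'} .$$
If $s,s'$ are in different classes, Step 1 and the hypothesis also show that $1_A$ is a function of $N$ mod $P_s+P_{s'}$.

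Now write $1_A=\Phi_s(N)$ mod $P_s$. Let $d_s$ be the density of the law of $N$ under $P_s$ with respect to its law under $P$. We have shown that $\Phi_s=\Phi_{s'}$ almost everywhere on $[d_sd_{s'}>0]$, for all $s,s'$. So these countably many functions patch together to one function of $N$, which equals $1_A$ mod $P$. ∎

This completes the proof of Theorem 3.0.

# Part III. A counterexample

## §7 A parity invisible to the occupation numbers

Our graphs may have loops, but no multiple edges. For simple random walk on a locally finite graph, prefixing an admissible word $w$ multiplies the measure $\sum_sP_s$ by $\prod_s\deg(s)^{-N_s(w)}$. So this measure is exchangeable on the Markov shift of paths in the graph. That shift is locally compact, and it is mixing if the graph is connected and has a loop.

**Theorem 7.0.** *For every $\varepsilon>0$ there are a connected, locally finite graph with loops, a vertex $o$ and a set $E\in\mathcal I$ such that simple random walk is transient and*
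$$P_o(E\,\triangle\,B)\ge\tfrac12-\varepsilon\qquad\text{for all }B\in\mathcal N .$$

The model is a classical example in the theory of filtrations (see [vH]). The successive differences of a sequence of bits do not determine its first term, but they do so together with any late term. We build a graph in which $N$ reveals such differences and conceals the bits.

**The graph.** Let $k_n\ge2$ $(n\ge1)$ be integers, to be chosen later. Put $K_1:=1$ and $K_{n+1}:=k_n^2K_n$. *Level $n$* has two sides $e\in\mathbb Z/2$. Side $e$ consists of the following disjoint sets of vertices, called *cells*:

- a *hub* $A_n^e$ of size $K_n$;
- a *reservoir* $D_n^e$ of size $k_n^3K_n$;
- cells $C_{n,i}^e$ $(1\le i\le k_n^3)$, each of size $K_n$.

We call $C_{n,i}^0\cup C_{n,i}^1$ a *corridor*. We put in all edges between the following pairs of cells:
$$(D_n^e,D_n^e),\quad(A_n^e,D_n^e),\quad(A_n^e,C_{n,i}^e),\quad(C_{n,i}^0,C_{n,i}^1),\quad(A_n^e,A_{n+1}^e).$$
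The first pair includes loops. One further vertex $o$ is joined to $A_1^0$ and $A_1^1$.

Vertices in the same cell have the same neighbours. So the sequence of cells visited is a Markov chain, and given this sequence the vertices are independent and uniform in their cells.

*Proof of Theorem 7.0.*

*Step 1. The upward walk.*

Let the *upward walk* be simple random walk from $o$ with steps to the previous level, or back to $o$, forbidden. When simple random walk first leaves level $n$, it goes down with probability at most $k_n^{-2}$. So the two walks can be coupled to agree forever with probability at least $1-\sum_nk_n^{-2}$.

Consider the upward walk in a level with $k_n=k$. Put $M:=k^3$ and $a:=k/(2k+1)$. From a hub it enters the reservoir with probability $a$, enters a uniformly chosen corridor with probability $a$, and otherwise moves up.

A visit to the reservoir lasts $1$ plus a geometric variable of mean $M$. (Geometric variables start at $0$.) A visit to a corridor lasts $\ell\ge1$ steps with probability $2^{-\ell}$. It ends at the opposite hub iff $\ell$ is even, which has probability $1/3$. Call such a visit a *crossing*. A crossing spends $\ell/2$ steps in each of the two cells, whatever its direction.

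Let $R_n$ be the number of crossings in level $n$, and $e_n$ the side on which the level is entered. Then $e_1$ is uniform, and
$$e_{n+1}=e_n+R_n\pmod 2. \tag{7.1}$$

The number of corridor visits in the level is geometric with mean $k$. The expected number of pairs of such visits is therefore $k^2$. So some corridor of the level is visited twice with probability at most $k^2/M=1/k$.

*Step 2. A level conceals the side of entry.*

Consider the joint law of $R=R_n$ and the occupation numbers of level $n$. Let $\eta(k)$ be the total variation distance between its versions for $e_n=0$ and $e_n=1$. We claim that $\eta(k)\to0$ as $k\to\infty$, uniformly in $K_n$.

The crossings cut the time in the level into $R+1$ *stays*, on alternate sides. For each stay record the triple $(t,d,r)$: the time spent in the hub, the time spent in the reservoir, and the number of corridor visits which are not crossings. Given $R$, these triples are independent, with a common law $\rho$ depending only on $k$. Let $Z^e$ be their sum over the stays on side $e$.

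Given $(R,Z^0,Z^1)$, the law of the occupation numbers of the level does not depend on $e_n$. Indeed, the corridor visits have independent uniform indices and independent lengths of prescribed parity, and the direction of a crossing does not affect the counts.

If $R$ is odd, the conditional law of $(Z^0,Z^1)$ does not depend on $e_n$ either. If $R=2j$, the two laws are $\rho^{*(j+1)}\otimes\rho^{*j}$ and $\rho^{*j}\otimes\rho^{*(j+1)}$. Now $R$ is geometric with mean $k/3$, so it tends to infinity in probability with $k$. It therefore suffices to prove that
$$\|\rho^{*j}-\rho^{*(j+1)}\|_{TV}\xrightarrow[j\to\infty]{}0\quad\text{uniformly in }k. \tag{7.2}$$

A departure from the hub ends the stay with probability $c:=1-5a/3$. In $j$ stays with total $(t,d,r)$, there are $l:=t-j-r$ visits to the reservoir. For $j,l\ge1$,
$$\rho^{*j}(t,d,r)=\frac{(t-1)!}{(j-1)!\,l!\,r!}\,c^j\,a^l\Big(\frac{2a}3\Big)^r\binom{d-1}{l-1}\frac{M^{d-l}}{(M+1)^d}.$$
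Replacing $j$ by $j+1$ replaces $l$ by $l-1$. So, for $l\ge2$,
$$\frac{\rho^{*(j+1)}(t,d,r)}{\rho^{*j}(t,d,r)}=\frac{l\,c}{j\,a}\cdot\frac{(l-1)M}{d-l+1}. \tag{7.3}$$

Under $\rho^{*j}$, the variable $l$ is a sum of $j$ independent geometric variables of mean $a/c\ge3/4$. Given $l$, the variable $d-l$ is a sum of $l$ independent geometric variables of mean $M$. A geometric variable of mean $m\ge3/4$ has variance $m(m+1)\le3m^2$.

By Chebyshev's inequality, both factors in (7.3) tend to $1$ in probability as $j\to\infty$, uniformly in $k$. The distance in (7.2) is the $\rho^{*j}$-expectation of $(1-\rho^{*(j+1)}/\rho^{*j})^+$, so (7.2) follows.

*Step 3. The event.*

We may assume $\varepsilon<1/2$. Choose the $k_n$ so that
$$\sum_n\big(\eta(k_n)+k_n^{-1}+k_n^{-2}\big)<\varepsilon .$$
By Step 1, simple random walk has positive probability of never returning to $o$. So it is transient.

For any sequence $x$, let $e_n(x)$ be the side of the first hub of level $n$ that it visits. Let $\widehat R_n(x)$ be the number of corridors of level $n$ whose total occupation is positive and even. Define
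$$E:=\Big\{x:\ \text{for all large }n,\ e_n(x)\text{ is defined and }e_n(x)=\sum_{i<n}\widehat R_i(x)\!\!\pmod2\Big\}.$$
A finite permutation changes no $\widehat R_i$ and only finitely many $e_n$. Hence $E\in\mathcal I$.

If the upward walk visits no corridor twice, then $\widehat R_n=R_n$ for all $n$. By (7.1), the events $E$ and $[e_1=0]$ thus differ, for the upward walk, with probability at most $\sum_nk_n^{-1}$.

Now couple two upward walks, with $e_1=0$ and $e_1=1$, one level at a time using Step 2. As long as their numbers of crossings agree, they enter the next level on opposite sides. So they have the same $N$ with probability at least $1-\sum_n\eta(k_n)$. Consequently, for the upward walk, any $B\in\mathcal N$ differs from $[e_1=0]$ with probability at least $\frac12-\sum_n\eta(k_n)$.

These two bounds and the coupling of Step 1 give $P_o(E\,\triangle\,B)\ge\frac12-\varepsilon$. ∎

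*Remark.* The degrees in this graph are unbounded. We do not know whether simple random walk on a transient graph of bounded degree can have $\mathcal I\ne\mathcal N$.
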